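\documentclass[letterpaper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{times}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[round]{natbib}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\bits}{\{0,1\}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\rA}{\mathrm{A}}
\newcommand{\rB}{\mathrm{B}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
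\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\lead}{lead}
\DeclareMathOperator{\exit}{exit}
\DeclareMathOperator{\Top}{Top}
\DeclareMathOperator{\prof}{prof}

\title{Refuting the Weak Direct Sum Conjecture for Total Functions\\ in Deterministic Communication Complexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Alice holds $x$, Bob holds $y$, and $D(f)$ is the number of bits they must exchange to compute $f(x,y)$ deterministically. How much can they save by solving $\ell$ instances of a total function together? Mackenzie and Saffidine showed that a small fixed fraction of the communication can be saved. This left open the weak form of the direct sum conjecture, which states that $D(f^\ell)=\Omega(\ell D(f))$.

We show that the weak form is false. For every large $k$ we construct a total Boolean function $f$ with
\[
D(f)\ge k\qquad\text{and}\qquad D(f^\ell)=O\!\left(\ell k\,\frac{\log\log k}{\log k}\right)\quad\text{for all }\ell\ge k .
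\]

The saving comes from a choice between two directions which costs $\Omega(\log n)$ bits in isolation, but only four bits per instance when many instances share an $n$-round conversation. We build a total function which forces a long sequence of these choices, although its certificates need to justify only a few of them.
\end{abstract}

\newpage

\section{Introduction}

In the model of \citet{yao}, two players each see part of the input to a function and exchange bits until its value is known. Their local computation is free. The deterministic communication complexity $D(f)$ is the number of bits that the best protocol uses in the worst case. Throughout this paper protocols are deterministic and functions are total, so that no promise relates the two inputs.

Given $\ell$ unrelated instances of $f$, the players can solve them one after the other with $\ell D(f)$ bits. The direct sum question asks how far the complexity $D(f^\ell)$ of the joint problem can fall below this. We show that the ratio between the two is unbounded.

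\subsection{Motivation}

Many lower bound strategies rely on the principle that independent tasks cannot share work. In communication complexity the best known is the programme of \citet{krw}, in which statements of this kind about certain relations would give super-logarithmic bounds on circuit depth. Total functions are the most basic setting in which to test the principle.

The conjecture has a strong form, $D(f^\ell)=\ell(D(f)-O(1))$, and a weak form,
\begin{equation}\label{eq:weak}
D(f^\ell)=\Omega(\ell\cdot D(f)).
\end{equation}
The strong form is false \citep{ms}. Its failure is compatible with the view that solving instances together changes only the constant in front of the complexity. Equation~\eqref{eq:weak} expresses that view, and it is the statement we refute.

\subsection{Related Work}

The closest work is that of \citet{ms}. They construct total functions for which $178$ instances can be solved together at a saving of about one part in $1{,}780{,}000$. Their functions force the players to alternate, and in each round a fraction of a bit is lost to rounding. They ask how far the constant can be improved and suggest that savings beyond a constant factor might be possible. We know of no later improvement, and \citet{ckms} record \eqref{eq:weak} as open.

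In the other direction, \citet{fknn} proved that $D(f^\ell)/\ell\ge\Omega(\sqrt{D(f)})-O(\log N)$ for total functions on $N$-bit inputs. \citet{ir} proved the bound $\ell\,(\Omega(D(f))/\log\rk f-\log\rk f)$, even for computing only the parity of the $\ell$ answers. Unbounded savings are known in other settings. Feder et al.\ give a \emph{partial} function of complexity $\Theta(\log N)$ and constant amortised complexity, and \citet{gkr} obtain large savings for distributional complexity.

Several of our tools come from earlier work. The players choose hash functions for all instances at once, as in \citet{fknn}, using the universal sets of \citet{ks}. Our basic choice problem is a restricted case of the elimination problem of \citet{abgkt}. We hide certificates in cheat sheets \citep{abk,anshu}, encoded by the inner product extractor of \citet{cg}. The markers that locate a sheet are instances of the list non-equality function of \citet{mehl}, and they play the part of the columns in the pointer functions of \citet{gpw}. Rank arguments for compositions with equality appear in \citet{lm}. Our Exchange Lemma is an entropy form of the random scale argument of \citet{drucker} and \citet{qv}. Finally, we restore density by projecting onto one of many coordinates, as do \citet{eirs}, \citet{rm} and \citet{ms}.

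\subsection{Overview of the Paper}

\paragraph{Organisation.} Section~\ref{sec:model} fixes the model and states the result. Section~\ref{sec:counter} gives the construction and the framework for analysing it. Section~\ref{sec:lower} proves the lower bound for one instance, with two computations deferred to Appendix~\ref{app}. Section~\ref{sec:upper} gives the protocol for many instances, refutes \eqref{eq:weak} and derives further consequences.

\paragraph{Discussion.} A protocol with $m$ leaves can be rebalanced to depth $O(\log m)$ \citep{kn}. Coding the transcripts of one protocol more tightly therefore saves at most a constant factor, and a different source of savings is needed.

Ours is a small problem that we call a \emph{switch}. It is solved by building a linear hash function on $n$-bit strings one coordinate at a time. Each player cares about just one coordinate, whose position is private. With one instance, the players in effect have to compare these positions, which takes about $\log n$ bits. With many instances they can afford to go through all $n$ coordinates together, and they never say which instance cares about which coordinate.

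A tree of switches gives a search problem with a multiplicative gap. The difficulty is to turn it into a function. A switch may allow both directions, and proving that it allows only one costs $n$ bits, far more than we saved. We get around this with certificates that describe a small subtree. Most branches of the subtree end at a cheap marker, which reveals where the certificate is stored. Only a few branches have to be excluded by expensive claims about switches. This is enough for the lower bound, because a short protocol can follow only a few branches to full depth.

We do not determine the largest possible ratio. For functions of complexity $k$ it is now known to be at least of order $\log k/\log\log k$, while the general lower bounds above allow a ratio of order $\sqrt k$. Whether a polynomial ratio is possible remains open.

\section{Two-Party Communication and the Direct Sum Conjecture}\label{sec:model}

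\subsection{Two-Party Communication Complexity}

\begin{definition}
A \emph{protocol} is a binary tree in which every internal node belongs to one player and carries a Boolean function of that player's input. This function selects the next node. Every leaf carries an output, and the \emph{cost} is the depth of the tree. We write $D(f)$ for the least cost of a protocol that computes $f$.
\end{definition}

The \emph{rows} of a node are the inputs of Alice that agree with her moves on the path to that node. Its \emph{columns} are defined in the same way for Bob. A pair of inputs reaches the node exactly when it consists of one of its rows and one of its columns.

Input sets are arbitrary finite sets. Duplicating rows and columns turns them into sets of bit strings without changing any complexity considered here. Logarithms are to base two, $[m]=\{1,\dots,m\}$, and ranks are over the reals. A string \emph{extends} each of its prefixes, itself included, and $\pi_{<i}$ denotes the first $i-1$ bits of $\pi$.

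\subsection{Direct Sum in Deterministic Communication Complexity}

The function $f^\ell$ maps $(x_1,\dots,x_\ell)$ and $(y_1,\dots,y_\ell)$ to $(f(x_1,y_1),\dots,f(x_\ell,y_\ell))$.

\begin{conjecture}[Weak Direct Sum Conjecture]\label{conj}
There are constants $\alpha>0$ and $C$ such that every total Boolean function $f$ and every $\ell\ge1$ satisfy $D(f^\ell)\ge\ell(\alpha D(f)-C)$.
\end{conjecture}

Our main result disproves this conjecture.

\begin{theorem}\label{thm:main}
There is an absolute constant $\kappa$ such that for every sufficiently large integer $k$ there is a total Boolean function $f$ with
\[
D(f)\ge k\qquad\text{and}\qquad \frac{D(f^\ell)}{\ell}\le\kappa\,k\,\frac{\log\log k}{\log k}\quad\text{for every }\ell\ge k .
\]
\end{theorem}

\section{The Counterexample}\label{sec:counter}

\subsection{Preliminary Definitions}

The construction has two parameters: a power of two $c\ge512$, and a multiple of four $r\ge8^c$. The other quantities are derived from them as follows.
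\begin{center}
\begin{tabular}{ll}
$n=4^c$ & length of the strings in a switch\\
$d=8\log c$, \quad $M=2^d=c^8$ & length and number of the exits of a maze\\
$A=c$, \quad $L=c^2$, \quad $b=c^3$ & addresses, markers per node and address, marker length\\
$t=ALb=c^6$, \quad $T=td$ & marker bits per node, depth of a maze\\
$h=rd$ & depth of the outer tree\\
$K=rT$ & length of a certificate
\end{tabular}
\end{center}
We will show that one instance costs $\Omega(Kc/d)$ bits and that many instances cost $O(K)$ bits each.

For a pair $z=(z_0,z_1)$ of distinct strings in $\bits^n$, let $\lead(z)\in[n]$ be the first position at which they differ.

\begin{definition}[Switch]
In a \emph{switch}, Alice holds a pair $x=(x_0,x_1)$ with $\lead(x)$ even and Bob holds a pair $y=(y_0,y_1)$ with $\lead(y)$ odd. A direction $\beta\in\bits$ is \emph{forced} if $x_\beta=y_\beta$. It is \emph{open} if $1-\beta$ is not forced.
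\end{definition}

Since $x\ne y$, at most one direction is forced. Hence some direction is always open, and a forced direction is the only open one.

\begin{definition}[Maze]
A \emph{maze} consists of one switch for each binary string $s$ of length less than $T$. A \emph{route} is a string $\pi\in\bits^T$. It is \emph{open} (respectively \emph{forced}) if for every $i\in[T]$ the direction $\pi_i$ is open (respectively forced) at the switch $\pi_{<i}$. We write $\exit(\pi)$ for the last $d$ bits of $\pi$.
\end{definition}

Again an open route always exists, and a forced route is the only open one.

\subsection{The Construction}

The \emph{outer tree} consists of the binary strings of length at most $h$. A \emph{junction} is a node whose length is a multiple of $d$ and less than $h$. An \emph{address} is an element of $[A]$. Let $\F$ be the field with $2^K$ elements. The input has three parts.
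\begin{itemize}
\item \emph{Mazes.} There is a maze at each junction $u$. We denote its switches by $(u,s)$, and write $\mathbf x$ and $\mathbf y$ for the collections of all of Alice's pairs and all of Bob's pairs.
\item \emph{Markers.} For each node $w$ of the outer tree, address $\sigma$ and $a\in[L]$, Alice holds $X_{w,\sigma,a}\in\bits^b$ and Bob holds $Y_{w,\sigma,a}\in\bits^b$. This marker is \emph{matched} if the two strings are equal.
\item \emph{Sheets.} For each address $\sigma$, Alice holds $P_\sigma\in\F^4$ and Bob holds $Q_\sigma\in\F^4$.
\end{itemize}
We call $(X,\mathbf x)$ and $(Y,\mathbf y)$ the \emph{core inputs}. A \emph{walk} is a leaf $o_1o_2\cdots o_r$ of the outer tree in which each $o_i\in\bits^d$ is the exit of an open route in the maze at $o_1\cdots o_{i-1}$. Every input has at least one walk.

A \emph{full subtree} is a set of nodes of the outer tree which contains the root, is closed under prefixes, and contains either both children of each of its nodes or neither.

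\begin{definition}[Certificate]\label{def:cert}
A \emph{certificate with address $\sigma$} consists of the following data and claims.
\begin{enumerate}
\item A full subtree $\cS$ with at most $5rc^2$ nodes.
\item For each $w\in\cS$, $\sigma'\ne\sigma$ and $a\in[L]$, a position in $[b]$ and a bit. The claim is that $X_{w,\sigma',a}$ has this bit at this position and $Y_{w,\sigma',a}$ has the opposite bit.
\item A set $\cU$ of at most $c^2$ junctions and, for each $u\in\cU$, a route $\pi^u$ and strings $e_1,\dots,e_T\in\bits^n$. The claim is that $x_\beta=e_i$ and $y_\beta=e_i$ at the switch $(u,\pi^u_{<i})$, where $\beta=\pi^u_i$, for every $i\in[T]$.

A node $w$ is \emph{cut off} if, for some $u\in\cU$, the node $w$ extends $u$ and neither of $w$ and $u\exit(\pi^u)$ extends the other.
\item For each leaf $w$ of $\cS$ that is not cut off, an index $a\in[L]$ and a string in $\bits^b$. The claim is that $X_{w,\sigma,a}$ and $Y_{w,\sigma,a}$ both equal this string.
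\end{enumerate}
The certificate is \emph{valid} if all its claims hold.
\end{definition}

Validity depends only on the core inputs, and it is the conjunction of a condition on Alice's input and a condition on Bob's.

A certificate can be written in $K=8rc^6\log c$ bits. Indeed, items 1, 2 and 4 take at most
\[
1+AL(\log b+1)+\log L+b\le4c^3\log c
\]
bits per node of $\cS$, so at most $20rc^5\log c\le K/4$ bits in all. Item 3 takes at most $2\log c+1+c^2h+c^2T(n+1)\le K/2$ bits, because $r\ge8^c\ge4c^2(n+1)$. For each address we fix an injective encoding of its certificates as elements of $\F$.

\begin{definition}[The Function]
The value of $f_{c,r}$ is $1$ if there is an address $\sigma$ such that the inner product $\ip{P_\sigma}{Q_\sigma}\in\F$ encodes a valid certificate with address $\sigma$. Otherwise it is $0$.
\end{definition}

This is a total Boolean function. Its main property is that any walk finds the right sheet.

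\begin{lemma}[Walk Lemma]\label{lem:walk}
Suppose that some certificate with address $\sigma$ is valid. Then every walk has a prefix carrying a matched marker, and every matched marker at the shortest such prefix has address $\sigma$.
\end{lemma}
\begin{proof}
A walk extends some leaf $w$ of $\cS$. If it also extends $u\in\cU$, then it extends $u\exit(\pi^u)$, because $\pi^u$ is forced. Two prefixes of the same walk are comparable, so $w$ is not cut off. By item 4, $w$ carries a matched marker. All prefixes of $w$ lie in $\cS$, so by item 2 none of them carries a matched marker with an address other than $\sigma$.
\end{proof}

\subsection{Further Definitions and Framework}

\subsubsection{Exchanging the Players' Pairs}

For $p\in[n]$, let $\mu_p$ be the uniform distribution on pairs $z$ with $\lead(z)=p$. Let $\mu_\rA$ be the average of $\mu_p$ over even $p$, and $\mu_\rB$ the average over odd $p$. These distributions have disjoint supports. Even so, they cannot be told apart from a short summary of each string. We write $\|\cdot\|$ for total variation distance.

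\begin{lemma}[Exchange Lemma]\label{lem:exchange}
For every $g:\bits^n\to\bits^H$, the distributions of $(g(z_0),g(z_1))$ under $z\sim\mu_\rA$ and under $z\sim\mu_\rB$ are at distance at most $6\sqrt{H/n}$.
\end{lemma}

The proof is in Appendix~\ref{app:exchange}. We will use the lemma for several switches at once.

\begin{corollary}\label{cor:exchange}
Let $G$ map $m$-tuples of pairs of $n$-bit strings to $\bits^H$. Suppose that each output bit depends on at most one of the two strings in each pair. Then the distributions of $G$ under $\mu_\rA^m$ and under $\mu_\rB^m$ are at distance at most $6m\sqrt{H/n}$.
\end{corollary}
\begin{proof}
Change the distribution of one pair at a time. Fix all the other pairs, and let $g(e)$ be the value of $G$ when the remaining pair is $(e,e)$. On a pair $(z_0,z_1)$, each bit of $G$ is read from a fixed position of $(g(z_0),g(z_1))$. Lemma~\ref{lem:exchange} therefore bounds each of the $m$ steps.
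\end{proof}

The next proposition is not needed later, but its proof is the model for our induction step.

\begin{proposition}
Finding an open direction in one switch requires at least $\log n-7$ bits.
\end{proposition}
\begin{proof}
Take a protocol of cost $C<\log n-7$. Let $g(e)$ record, for each leaf $\tau$ and each $\beta$, whether $\tau$ has a column $y'$ with $y'_\beta=e$. This takes $H\le2^{C+1}<n/36$ bits. By Lemma~\ref{lem:exchange} there are inputs $x$ of Alice and $y$ of Bob with $g(x_\beta)=g(y_\beta)$ for both $\beta$. Let $\tau$ be the leaf they reach. For each $\beta$, the leaf $\tau$ has a column $y'$ with $y'_\beta=x_\beta$. So each direction is forced on some input reaching $\tau$, and the output at $\tau$ cannot always be open.
\end{proof}

\subsubsection{Stages and Rich Sets}

The lower bound moves through the mazes $d$ switches at a time.

\begin{definition}[Stage]
A \emph{stage} of \emph{level} $j\in\{0,\dots,t-1\}$ is a pair $\lambda=(u,s)$, where $u$ is a junction and $s\in\bits^{jd}$. The set $\Gamma(\lambda)$ consists of the switches $(u,s')$ with $s'$ extending $s$, together with all switches at junctions that properly extend $u$. The set $\Top(\lambda)$ consists of the $M-1$ switches $(u,ss')$ with $|s'|<d$. An \emph{outcome} is a string $o\in\bits^d$, and it leads to the stage
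\[
\lambda o=\begin{cases}(u,so)&\text{if }j<t-1,\\(uo,\varnothing)&\text{if }j=t-1.\end{cases}
\]
\end{definition}

We form $\lambda o$ only when $|u|<h/2$, so it is always a stage. There is a partition
\begin{equation}\label{eq:partition}
\Gamma(\lambda)=\Top(\lambda)\sqcup\bigsqcup_{o}\Gamma_o\sqcup V,
\qquad\text{with}\quad\Gamma(\lambda o)=\Gamma_o\sqcup V\quad\text{and}\quad\Top(\lambda o)\subseteq\Gamma_o .
\end{equation}
For $j<t-1$, the set $\Gamma_o$ is the part of the current maze from $so$ downwards and $V$ consists of the later mazes. For $j=t-1$, we have $\Gamma_o=\Gamma(\lambda o)$ and $V=\varnothing$.

An \emph{assignment} to a set of switches gives one player's pair at each of them. We measure sets of assignments by the product of copies of $\mu_\rA$ for Alice and of $\mu_\rB$ for Bob. Put
\[
\Delta_j=1+j(c+3).
\]

\begin{definition}[Rich Set]
Let $\lambda$ have level $j$ and let $Z$ be a set of assignments to $\Gamma(\lambda)$. The \emph{fibre} of $Z$ over an assignment $z$ to $\Top(\lambda)$ is the set of assignments to $\Gamma(\lambda)\setminus\Top(\lambda)$ which complete $z$ to an element of $Z$. We call $z$ \emph{heavy} if its fibre has measure at least $2^{-\Delta_j}$. We call $Z$ \emph{rich at $\lambda$} if the heavy assignments have measure at least $7/8$.
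\end{definition}

A rich set is non-empty, and a superset of a rich set is rich.

\subsubsection{Rank}

We follow the markers by means of the rank of an auxiliary matrix $\Psi$. We write $\Psi[\cA,\cB]$ for its submatrix with rows $\cA$ and columns $\cB$.

\begin{observation}\label{obs:rank}
Let $\Psi$ have rank $\rho$.
\begin{enumerate}
\item If $\Psi$ is partitioned into at most $m$ rectangles, one of them has rank at least $\rho/m$.
\item Suppose that a random experiment deletes each row with probability at most $1/4$ and each column with probability at most $1/4$, with arbitrary dependence. Then some result of the experiment leaves rank at least $\rho/2$.
\end{enumerate}
\end{observation}
\begin{proof}
The first part is subadditivity of rank. For the second, fix a non-singular $\rho\times\rho$ submatrix. In expectation at most $\rho/2$ of its rows and columns are deleted, and each deletion lowers its rank by at most one.
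\end{proof}

\section{Lower Bound Proof}\label{sec:lower}

In this section we prove the following bound.

\begin{theorem}\label{thm:lower}
$D(f_{c,r})>rtc/8$.
\end{theorem}

\subsection{Core Lemmas}

There is one lemma for each part of the input. The first removes the sheets. It rests on a standard property of the inner product, which we prove in Appendix~\ref{app:ip}.

\begin{lemma}\label{lem:ip}
If $\cP,\cQ\subseteq\F^4$ both have size at least $|\F|^3$, then every element of $\F$ equals $\ip PQ$ for some $P\in\cP$ and $Q\in\cQ$.
\end{lemma}

\begin{lemma}[Sheet Lemma]\label{lem:sheet}
Suppose that $D(f_{c,r})\le rtc/8$. Then there is a protocol $\Pi$ on the core inputs, of cost at most $rtc/4$, whose leaves carry labels $(\gamma,\sigma)\in\bits\times[A]$ with the following properties.
\begin{enumerate}
\item If $\gamma=1$, every pair of core inputs reaching the leaf has a valid certificate.
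\item If $\gamma=0$, no pair of core inputs reaching the leaf has a valid certificate with address $\sigma$.
\end{enumerate}
\end{lemma}
\begin{proof}
The players simulate a protocol for $f_{c,r}$ of cost $C\le rtc/8$. Alice keeps the set of tuples $(P_1,\dots,P_A)$ which, together with her core input, agree with her messages so far. At each of her turns she sends a bit that keeps at least half of this set. Bob does the same with his sheets. They reach a leaf, with output $\gamma$, and both sets then have density at least $2^{-C}$.

Call an address $\sigma$ \emph{thin} for a player if the projection of that player's set onto the sheet $\sigma$ has density less than $2^{-K}$. The density of a set is at most the product of the densities of its projections. Each player therefore has at most $C/K\le c/(8d)<A/2$ thin addresses. Alice sends her set of thin addresses, and Bob names an address $\sigma$ that is thin for neither player. The total cost is at most $C+A+\log A\le rtc/4$.

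Any choice of sheets from the two sets gives an input on which $f_{c,r}=\gamma$. This proves the first property. By Lemma~\ref{lem:ip}, the sheets can be chosen so that $\ip{P_\sigma}{Q_\sigma}$ is any prescribed element of $\F$. If a certificate with address $\sigma$ were valid, prescribing its encoding would show that $\gamma=1$. This proves the second property.
\end{proof}

Next we treat the markers. Let $v$ be their total number, and let $I$ and $J$ be the $2^b\times2^b$ identity and all-ones matrices. Define
\[
\Psi_0=(J-I)^{\otimes v},
\]
with rows indexed by $X$ and columns by $Y$. An entry of $\Psi_0$ is non-zero exactly when no marker is matched. The eigenvalues of $J-I$ are $2^b-1$ and $-1$, so $\Psi_0$ has full rank $2^{bv}$.

\begin{lemma}[Marker Lemma]\label{lem:marker}
Let $\sigma$ be an address, and suppose that $\rk\Psi_0[\cA,\cB]\ge2^{bv-rtc/2}$. Then there are $X\in\cA$, $Y\in\cB$, a full subtree $\cS$ and a set $\cF\subseteq\cS$ such that:
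\begin{enumerate}
\item no marker with an address other than $\sigma$ is matched;
\item $\cF$ contains all internal nodes of $\cS$, and any leaf of $\cS$ in $\cF$ has length $h$;
\item every leaf of $\cS$ outside $\cF$ carries a matched marker with address $\sigma$;
\item $|\cF|\le2rc^2$ and $|\cS|\le5rc^2$.
\end{enumerate}
\end{lemma}
\begin{proof}
We maintain a tensor product with one factor per marker, starting from $\Psi_0$. All ranks are taken on $\cA\times\cB$. To \emph{test} a marker whose factor is $J-I$, write the current matrix as the difference of the two matrices in which that factor is replaced by $J$ and by $I$. If the version with $I$ has at least half the current rank, adopt it and call the test a success. Otherwise adopt the version with $J$, which then has at least half the current rank, and call the test a failure.

Visit nodes of the outer tree, starting at the root. At a node $w$, test the markers $(w,\sigma,1),\dots,(w,\sigma,L)$ in turn and stop at the first success. If all $L$ tests fail, put $w$ in $\cF$ and, if $|w|<h$, visit both its children. Let $\cS$ be the set of visited nodes. It is a full subtree, property 2 holds, and $|\cS|\le2|\cF|+1$.

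The final matrix has positive rank, so it has a non-zero entry $(X,Y)\in\cA\times\cB$. At this entry the markers with factor $I$ are matched and those with factor $J-I$ are not. This gives properties 1 and 3.

Suppose that there were $\varphi$ failures and $\psi$ successes. The final matrix has $\varphi$ factors of rank one, so
\[
2^{bv-rtc/2-\varphi-\psi}\le2^{b(v-\varphi)},\qquad\text{that is,}\qquad(b-1)\varphi\le rtc/2+\psi .
\]
Since $\varphi\ge L|\cF|$ and $\psi\le|\cS|\le2|\cF|+1$, we obtain
\[
\tfrac12bL\,|\cF|\le\bigl((b-1)L-2\bigr)|\cF|\le rtc/2+1\le rtc .
\]
Thus $|\cF|\le2rtc/(bL)=2rc^2$, and property 4 follows.
\end{proof}

The last lemma concerns the mazes. It says that a bounded amount of information cannot affect more than a small fraction of the $M$ outcomes.

\begin{lemma}[Projection Lemma]\label{lem:projection}
Let $\lambda$ have level $j$, and let $Z$ be a set of assignments to $\Gamma(\lambda)\setminus\Top(\lambda)$ of measure at least $\delta=2^{-\Delta_j-c-1}$. Then for all but at most $M/16$ outcomes $o$, the projection of $Z$ onto $\Gamma(\lambda o)$ is rich at $\lambda o$.
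\end{lemma}
\begin{proof}
We use the partition \eqref{eq:partition}. Let $Z'$ be the set of assignments to $\bigsqcup_o\Gamma_o$ whose completions to $Z$ on $V$ have measure at least $\delta/2$. (If $V=\varnothing$, then $Z'=Z$.) The set $Z'$ has measure at least $\delta/2$. Let $Z'_o$ be its projection onto $\Gamma_o$. The product of the measures of the sets $Z'_o$ is at least $\delta/2$, so the number of them with measure below $15/16$ is at most
\[
16\ln(2/\delta)\le16(j+1)(c+3)\le16c^6(c+3)\le M/16 .
\]

Let $o$ be any other outcome. By Markov's inequality, the assignments to $\Top(\lambda o)$ whose completions to $Z'_o$ have measure at least $1/2$ themselves have measure at least $7/8$. Consider the fibre over one of them of the projection of $Z$ onto $\Gamma_o\sqcup V$. If $j<t-1$, this fibre has measure at least $\frac12\cdot\frac\delta2=2^{-\Delta_{j+1}}$. If $j=t-1$, then $V=\varnothing$ and it has measure at least $\frac12=2^{-\Delta_0}$. In both cases this is the bound required at $\lambda o$.
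\end{proof}

\subsection{Inductive Proof of the Lower Bound}

Fix a protocol $\Pi$ on the core inputs. We descend through $\Pi$ and through the mazes together, recording the directions that we have forced.

\begin{definition}[State]
A \emph{trail} $\theta$ is a set of triples consisting of a switch, a direction $\beta$ and a string $e\in\bits^n$. A core input of Alice is \emph{compatible} with $(\nu,\theta)$, where $\nu$ is a node of $\Pi$, if it is a row of $\nu$ and has $x_\beta=e$ at the switch of every triple in $\theta$.

A \emph{state} is a triple $(\nu,\lambda,\theta)$, where $\lambda$ is a stage. A value $X$ of Alice's markers is \emph{alive} in this state if the set
\[
\bigl\{\mathbf x|_{\Gamma(\lambda)}:(X,\mathbf x)\text{ is compatible with }(\nu,\theta)\bigr\}
\]
is rich at $\lambda$. The definitions for Bob are the same, with columns and $y_\beta=e$. For a real matrix $\Psi$ indexed by the values $X$ and $Y$, the \emph{$\Psi$-rank} of the state is the rank of $\Psi$ on the alive rows and columns.
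\end{definition}

If both core inputs are compatible with $(\nu,\theta)$, then they reach $\nu$ and every direction listed in $\theta$ is forced.

\paragraph{Advancing Once.} The induction step lets the protocol send $c$ bits while we move down only $d=8\log c$ switches.

\begin{lemma}[Advancing Lemma]\label{lem:advance}
Let $(\nu,\lambda,\theta)$ be a state of $\Psi$-rank $\rho$, where $\lambda=(u,s)$ and $|u|<h/2$. Let $O$ be a set of at least $M/2$ outcomes. Then there is a state $(\tau,\lambda o,\theta')$ of $\Psi$-rank at least $2^{-c-2}\rho$ such that:
\begin{enumerate}
\item $o\in O$;
\item $\tau$ lies in the subtree of $\nu$, and is either $c$ steps below $\nu$ or a leaf;
\item $\theta'$ is obtained from $\theta$ by adding, for each $i\in[d]$, a triple with switch $(u,so_{<i})$ and direction $o_i$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $j$ be the level of $\lambda$. Let $\cN$ consist of the nodes $c$ steps below $\nu$ and the leaves in the subtree of $\nu$ at smaller distance, so that $|\cN|\le2^c$.

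\emph{Profiles.} Let $z$ give an arbitrary pair of $n$-bit strings to each switch of $\Top(\lambda)$. For an outcome $o$, let $\theta(z,o)$ be the extension of $\theta$ described in item 3 in which the $i$th new string is component $o_i$ of the pair that $z$ gives to $(u,so_{<i})$. The \emph{profile} $\prof_Y(z)$ has one bit for each $\tau\in\cN$ and each outcome $o$. This bit is $1$ if $Y$ is alive in the state $(\tau,\lambda o,\theta(z,o))$. We define $\prof_X(z)$ in the same way. A profile has at most $M2^c$ bits, and each bit depends on at most one string of each pair in $z$.

For $X$ or $Y$ alive in $(\nu,\lambda,\theta)$, we say that $z$ is heavy for it if $z$ is heavy for the rich set in the definition of being alive.

\emph{Claim.} If $z$ is heavy for $Y$, there is a core input $(Y,\mathbf y)$ compatible with $(\nu,\theta)$ such that, for every $\tau\in\cN$ having $(Y,\mathbf y)$ as a column, the bit $(\tau,o)$ of $\prof_Y(z)$ is $1$ for all but at most $M/16$ outcomes $o$. The same holds for Alice.

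To prove the claim, let $Z_\tau$ be the set of restrictions to $\Gamma(\lambda)\setminus\Top(\lambda)$ of those $\mathbf y$ which equal $z$ on $\Top(\lambda)$ and for which $(Y,\mathbf y)$ is compatible with $(\tau,\theta)$. Call $Z_\tau$ small if its measure is less than $2^{-\Delta_j-c-1}$. The small sets have total measure less than $2^{-\Delta_j}$, so some element of the fibre over $z$ lies in none of them. Choose $(Y,\mathbf y)$ compatible with $(\nu,\theta)$ which restricts to $z$ and to this element. If $(Y,\mathbf y)$ is a column of $\tau$, then the element lies in $Z_\tau$, so $Z_\tau$ is not small. By Lemma~\ref{lem:projection}, its projection onto $\Gamma(\lambda o)$ is rich for all but at most $M/16$ outcomes $o$. Every input contributing to $Z_\tau$ equals $z$ on $\Top(\lambda)$ and is therefore compatible with $(\tau,\theta(z,o))$. Hence $Y$ is alive in $(\tau,\lambda o,\theta(z,o))$ for all these outcomes. The argument for Alice is identical, and the claim is proved.

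\emph{Choosing the top.} Draw an assignment $z$ to $\Top(\lambda)$ from Alice's distribution $\mu_\rA^{M-1}$. Call an alive $X$ \emph{ready} if $z$ is heavy for $X$. This has probability at least $7/8$. Call an alive $Y$ \emph{ready} if there is an assignment $z^Y$ of Bob which is heavy for $Y$ and satisfies
\[
\prof_Y(z^Y)=\prof_Y(z).
\]
This is an event about $\prof_Y(z)$, and it would have probability at least $7/8$ if $z$ were drawn from $\mu_\rB^{M-1}$. By Corollary~\ref{cor:exchange}, its probability under $\mu_\rA^{M-1}$ is smaller by at most
\[
6M\sqrt{M2^c/n}=6c^{12}2^{-c/2}\le1/8 .
\]
By Observation~\ref{obs:rank} we can fix $z$ so that $\Psi$ has rank at least $\rho/2$ on the ready rows and columns.

\emph{Running the protocol.} Give each ready $X$ the core input provided by the claim for $z$. Give each ready $Y$ the core input provided by the claim for $z^Y$. All pairs of these inputs reach $\nu$, and continuing $\Pi$ until it reaches $\cN$ partitions the ready rows and columns into at most $2^c$ rectangles. One of them, $\cA\times\cB$ at a node $\tau$, has rank at least $2^{-c-1}\rho$.

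\emph{Choosing the outcome.} Each $X\in\cA$ is alive in $(\tau,\lambda o,\theta(z,o))$ for all but at most $M/16$ outcomes $o$. So is each $Y\in\cB$, because $\prof_Y(z)=\prof_Y(z^Y)$. For a uniformly random $o\in O$, each row and each column therefore fails to be alive with probability at most $1/8$. By Observation~\ref{obs:rank}, some $o\in O$ gives a state of $\Psi$-rank at least $2^{-c-2}\rho$.
\end{proof}

Starting from a stage $(u,\varnothing)$, applying the lemma $t$ times \emph{crosses} the maze at $u$. The trail gains a complete route $\pi^u$, with a string for each of its switches. The exit of $\pi^u$ is the last outcome, and the new stage is $(u\exit(\pi^u),\varnothing)$.

\paragraph{Completing the Input.} We now follow the protocol to a leaf and find an input on which the label of that leaf is wrong.

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Suppose that $D(f_{c,r})\le rtc/8$, and let $\Pi$ be given by Lemma~\ref{lem:sheet}. Start at the root of $\Pi$, at the stage $(\varnothing,\varnothing)$, with the empty trail. Every $X$ and $Y$ is alive, so the $\Psi_0$-rank is $2^{bv}$. Cross $r/4$ mazes by applying Lemma~\ref{lem:advance} $rt/4$ times, with $\Psi=\Psi_0$ and all outcomes allowed. Since $\Pi$ has cost at most $rtc/4$, we are now at a leaf $\nu$, with some label $(\gamma,\sigma)$. The sets $\cA$ and $\cB$ of alive values satisfy
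\[
\rk\Psi_0[\cA,\cB]\ge2^{bv-(c+2)rt/4}\ge2^{bv-rtc/2}.
\]

Suppose first that $\gamma=1$. A non-zero entry of $\Psi_0[\cA,\cB]$ gives alive values $X$ and $Y$ with no matched marker. They extend to core inputs reaching $\nu$. By Lemma~\ref{lem:walk} these inputs have no valid certificate, which contradicts Lemma~\ref{lem:sheet}.

Suppose now that $\gamma=0$. Let $X,Y,\cS,\cF$ be given by Lemma~\ref{lem:marker} for the address $\sigma$. We cross another $r/4$ mazes, this time taking for $\Psi$ the matrix with a single $1$ at $(X,Y)$. The node $\nu$ does not change, and the $\Psi$-rank stays positive, so $X$ and $Y$ stay alive. In the last step of the maze at $u$, we let $O$ be the set of outcomes $o$ such that
\[
|\{w\in\cF:w\text{ extends }uo\}|\le\frac2M\,|\{w\in\cF:w\text{ extends }u\}| .
\]
At least $M/2$ outcomes qualify. In all other steps we allow every outcome. We arrive at a junction $u^*$ of length $h/2$. The number of nodes of $\cF$ extending $u^*$ is at most $2rc^2\cdot2^{-r/4}<1$, so there are none.

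Extend $X$ and $Y$ to core inputs compatible with $\nu$ and the final trail. For each junction $u$ that is a proper prefix of $u^*$, these inputs force the route $\pi^u$, and $u\exit(\pi^u)$ is a prefix of $u^*$. We construct a valid certificate with address $\sigma$ and subtree $\cS$.

Let $w$ be a leaf of $\cS$ that lies in $\cF$. It has length $h$ and does not extend $u^*$. Let $u(w)$ be the longest junction that is a prefix of both $w$ and $u^*$. Then $u(w)$ is a proper prefix of $u^*$, and neither of $w$ and $u(w)\exit(\pi^{u(w)})$ extends the other. Let $\cU$ be the set of all these junctions $u(w)$. With the routes and strings from the trail, the claims in item 3 of Definition~\ref{def:cert} hold, and every leaf of $\cS$ in $\cF$ is cut off.

The junction $u(w)$ is determined by the first $h/2$ bits of $w$. Leaves with different values of $u(w)$ therefore have no common prefix of length greater than $h/2$. Each such leaf has $h/2$ prefixes of length greater than $h/2$, and all of them lie in $\cF$. Consequently
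\[
|\cU|\le\frac{|\cF|}{h/2}\le\frac{4c^2}{d}\le c^2 .
\]
The remaining items of Definition~\ref{def:cert} are supplied by properties 4, 1 and 3 of Lemma~\ref{lem:marker}. We have found core inputs that reach $\nu$ and have a valid certificate with address $\sigma$. This again contradicts Lemma~\ref{lem:sheet}.
\end{proof}

\section{Upper Bound Proof and Refutation of the Conjecture}\label{sec:upper}

\subsection{Upper Bound for Many Instances}

We first show that a player can prescribe $m$ bits of a common string for about $m$ bits of communication, without saying where they are.

\begin{lemma}\label{lem:universal}
Suppose that one player holds a set of $m$ coordinates in $[\ell]$ and a desired bit for each. By sending at most $m+3\log(2\ell)$ bits, that player can specify a string in $\bits^\ell$ which has the desired bits.
\end{lemma}
\begin{proof}
For each $m$, choose a list of $2^m\cdot2\ell^2$ independent uniform strings. There are at most $(2\ell)^m$ possible requests, and the list misses any one of them with probability at most $e^{-2\ell^2}$. Since $(2\ell)^\ell e^{-2\ell^2}<1$, some list meets every request. The players fix such lists in advance. Sending $m$ takes at most $\log\ell+1$ bits, and sending an index in the list takes at most $m+2\log\ell+2$ bits.
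\end{proof}

\begin{lemma}\label{lem:batch}
Open directions in $\ell$ switches can be found with at most $4\ell+3n\log(2\ell)$ bits.
\end{lemma}
\begin{proof}
For each switch $(x,y)$ the players construct a common vector $\eta\in\bits^n$ such that, modulo two,
\[
\ip\eta{x_0\oplus x_1}=1\qquad\text{and}\qquad\ip\eta{y_0\oplus y_1}=0 .
\]
They fix the coordinates in the order $p=n,n-1,\dots,1$. Alice chooses the even coordinates and Bob the odd ones. The vector $x_0\oplus x_1$ is zero before position $\lead(x)$ and has a one there. When Alice comes to this position, exactly one value of $\eta_p$ satisfies her equation, and the coordinates chosen afterwards do not affect it. She has no requirement at any other position. The same is true of Bob at position $\lead(y)$.

At each position $p$, its owner uses Lemma~\ref{lem:universal} to choose $\eta_p$ in all $\ell$ switches at once. There are $2\ell$ requirements in total, so this costs at most $2\ell+3n\log(2\ell)$ bits.

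Alice now sends $\ip\eta{x_0}$ for each switch, which also determines $\ip\eta{x_1}$. There is exactly one $\beta$ with $\ip\eta{x_\beta}=\ip\eta{y_\beta}$, and Bob announces it. Then $x_{1-\beta}\ne y_{1-\beta}$, so $\beta$ is open.
\end{proof}

\begin{theorem}\label{thm:upper}
For every $\ell\ge1$ we have $D(f_{c,r}^\ell)\le K\bigl(11\ell+3n\log(2\ell)\bigr)$. In particular, $D(f_{c,r}^\ell)\le12K\ell$ whenever $\ell\ge8^c$.
\end{theorem}
\begin{proof}
The players find a walk in every instance, moving through one switch of each instance at a time. This takes $rT=K$ applications of Lemma~\ref{lem:batch}.

They then finish each instance separately. Alice sends her markers at the $h+1$ prefixes of the walk, using $(h+1)t=K+t$ bits. Bob either reports that none is matched, in which case the output is $0$, or names the address $\sigma$ of a matched marker at the shortest prefix that has one. Alice sends $P_\sigma$ and Bob returns $\ip{P_\sigma}{Q_\sigma}$, using $5K$ bits. If this element encodes a certificate with address $\sigma$, each player sends one bit to say whether the claims about their own input hold. The output is $1$ if both agree, and $0$ in every other case.

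An output of $1$ is correct by the definition of $f_{c,r}$. Conversely, suppose that some sheet encodes a valid certificate with its own address. By Lemma~\ref{lem:walk}, Bob names that address, and the output is $1$.

Finishing an instance costs at most $6K+t+\log A+3\le7K$ bits, which gives the first bound. If $\ell\ge8^c$, then $3n\log(2\ell)\le3\ell^{2/3}\log(2\ell)\le\ell$, which gives the second.
\end{proof}

\subsection{The Weak Direct Sum Conjecture is False}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $c$ be the largest power of two with $16^c\le k$. Then $\frac18\log k<c\le\frac14\log k$, and $c\ge512$ once $k$ is large. Let $r$ be the least multiple of four with $rc^7/8\ge k$. We have $r\ge16^c/c^7\ge8^c$, so $f=f_{c,r}$ is defined. As $tc=c^7$, Theorem~\ref{thm:lower} gives $D(f)\ge k$.

By the minimality of $r$ we have $rc^7/8\le k+c^7/2\le2k$. Hence $K=8rc^6\log c\le128k(\log c)/c$. Every $\ell\ge k$ satisfies $\ell\ge8^c$, so Theorem~\ref{thm:upper} gives
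\[
\frac{D(f^\ell)}{\ell}\le12K\le1536\,k\,\frac{\log c}{c}\le12288\,k\,\frac{\log\log k}{\log k}. \qedhere
\]
\end{proof}

This refutes Conjecture~\ref{conj}. Since any function of the $\ell$ answers can be computed once all of them are known, it also rules out a lower bound of $\Omega(\ell D(f))$ for their parity, conjunction or disjunction.

The number of instances does not have to grow with the complexity of the function.

\begin{corollary}
For every sufficiently large $\ell$ there are total Boolean functions $f$ of arbitrarily large complexity with
\[
D(f^\ell)\le O\!\left(\frac{\log\log\ell}{\log\ell}\right)\cdot\ell\,D(f),
\]
where the implied constant is absolute.
\end{corollary}
\begin{proof}
Let $c$ be the largest power of two with $8^c\le\ell$, so that $c=\Theta(\log\ell)$, and take $f=f_{c,r}$ for any admissible $r$. Theorem~\ref{thm:lower} gives $D(f)\ge Kc/(64\log c)$, which tends to infinity with $r$. Theorem~\ref{thm:upper} gives $D(f^\ell)\le12K\ell$.
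\end{proof}

The inputs of $f_{c,r}$ are very long. They can be shortened with the following condensation theorem, which we use only for the last corollary.

\begin{theorem}[{\citealp[Corollary~1.2]{mack}}]\label{thm:condense}
Every finite total Boolean matrix of deterministic communication complexity $k\ge4$ has a $2^{k-2}\times2^{k-2}$ submatrix of complexity at least $(k-\lceil\log(k+1)\rceil-1)/3$.
\end{theorem}

\begin{corollary}
For every sufficiently large $N$ there is a function $f_N:\bits^N\times\bits^N\to\bits$ with
\[
D(f_N)\ge\frac N4\qquad\text{and}\qquad\frac{D(f_N^\ell)}{\ell}=O\!\left(N\,\frac{\log\log N}{\log N}\right)\quad\text{for every }\ell\ge2N .
\]
\end{corollary}
\begin{proof}
Take the function $f$ of Theorem~\ref{thm:main} with $k=N+2$. If a matrix of complexity $k'$ is given one more row, its complexity is at most $1+\max(k',1)$, because Alice can begin by saying whether she holds the new row. Deleting rows of $f$ one at a time therefore produces a submatrix of complexity exactly $N+2$. Theorem~\ref{thm:condense} gives a $2^N\times2^N$ submatrix of it with complexity at least $N/4$ for large $N$. Let $f_N$ be this submatrix. A protocol for $f^\ell$ also computes $f_N^\ell$.
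\end{proof}

\appendix
\section{Details of the Lower-Bound Argument}\label{app}

\subsection{The Exchange Lemma}\label{app:exchange}

\begin{proof}[Proof of Lemma~\ref{lem:exchange}]
Let $\omega$ be uniform in $\bits^n$. For a string $e$ of length at most $n$, let $G_e$ be the distribution of $g(\omega)$ conditioned on $\omega$ extending $e$. Put
\[
\varepsilon_p=\E\,\|G_{\omega_{\le p}}-G_{\omega_{<p}}\| .
\]
Pinsker's inequality and convexity give $\varepsilon_p^2\le\frac12\,\mathrm I(g(\omega);\omega_p\mid\omega_{<p})$, where mutual information is measured in bits. By the chain rule, $\sum_p\varepsilon_p^2\le H/2$. By Cauchy--Schwarz, $\sum_p\varepsilon_p\le\sqrt{nH/2}$.

Let $R_p$ be the distribution of $(g(z_0),g(z_1))$ under $\mu_p$. A sample from $\mu_p$ is obtained by choosing a uniform prefix $e\in\bits^{p-1}$ and a uniform bit $\beta$, and then extending $e\beta$ and $e(1-\beta)$ independently and uniformly. Thus
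\[
R_p=\E\bigl[G_{e\beta}\otimes G_{e(1-\beta)}\bigr].
\]
For $0\le p\le n$, define also $S_p=\E[G_{\omega_{\le p}}\otimes G_{\omega_{\le p}}]$. Replacing the two factors by $G_e$ one at a time shows that
\[
\|R_p-S_{p-1}\|\le2\varepsilon_p\qquad\text{and}\qquad\|S_p-S_{p-1}\|\le2\varepsilon_p .
\]
Passing from $R_{2i}$ to $R_{2i-1}$ through $S_{2i-1}$ and $S_{2i-2}$, we get
\[
\|R_{2i}-R_{2i-1}\|\le2\varepsilon_{2i}+4\varepsilon_{2i-1}.
\]
The two distributions in the lemma are the averages of $R_{2i}$ and of $R_{2i-1}$ over $i\in[n/2]$. Their distance is at most
\[
\frac8n\sum_p\varepsilon_p\le8\sqrt{\frac H{2n}}\le6\sqrt{\frac Hn}. \qedhere
\]
\end{proof}

\subsection{The Inner Product}\label{app:ip}

\begin{proof}[Proof of Lemma~\ref{lem:ip}]
Let $\chi$ be a non-trivial additive character of $\F$. By Cauchy--Schwarz and orthogonality,
\[
\Bigl|\sum_{P\in\cP}\sum_{Q\in\cQ}\chi(\ip PQ)\Bigr|^2\le|\cP|\sum_{P\in\F^4}\Bigl|\sum_{Q\in\cQ}\chi(\ip PQ)\Bigr|^2=|\cP|\,|\cQ|\,|\F|^4 .
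\]
By Fourier inversion, the number of pairs in $\cP\times\cQ$ with any prescribed inner product is at least
\[
\frac1{|\F|}\Bigl(|\cP|\,|\cQ|-(|\F|-1)\,|\F|^2\sqrt{|\cP|\,|\cQ|}\Bigr).
\]
This is positive because $\sqrt{|\cP|\,|\cQ|}\ge|\F|^3$.
\end{proof}

\end{document}
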